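\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,lmodern}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\title{On mass quantization and soliton resolution for large solutions of the mass-critical inhomogeneous NLS equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We study blow-up for the mass-critical inhomogeneous nonlinear Schr\"odinger (INLS) equation on $\R$,
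$$i\partial_tu+\partial_x^2u+|x|^{-b}|u|^{4-2b}u=0,\qquad 0<b<1,$$
and for its endpoint $b=1$, where the weight is a Dirac mass. Let $Q$ be the ground state. We show that there is an absolute constant $c_0>0$ such that every finite time blow-up solution in $H^1$ with $(1-b)\|u_0\|_{L^2}^2\le c_0\|Q\|_{L^2}^2$ splits in $L^2$ into one rescaled copy of $Q$ and a fixed function. In particular, the singularity carries exactly the mass of $Q$. For $b=1$ this settles the mass quantization problem for all data. For $b$ near $1$ it covers arbitrarily large multiples of the ground state mass, and the order $(1-b)^{-1}$ is optimal. Soliton resolution for global solutions of finite variance follows. The proof rests on a compact weighted embedding that is uniform as $b\to1$ and the mass tends to infinity.
\end{abstract}

\section{Introduction}
This paper is about the singularities of the initial value problem
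\begin{equation}\label{PVI}
\begin{cases}
i\partial_tu+\partial_x^2u+\mu_b|u|^{2\sigma}u=0,\quad x\in\R,\ t>0,\\
u(\cdot,0)=u_0\in H^1(\R),
\end{cases}
\end{equation}
where $0<b\le 1$, $\sigma=2-b$, and
$$\mu_b=(1-b)|x|^{-b}\quad\text{if } b<1,\qquad \mu_1=2\delta_0 .$$
For $b<1$ this is the mass-critical inhomogeneous nonlinear Schr\"odinger (INLS) equation. The factor $1-b$ disappears on multiplying $u$ by a constant. We keep it so that $\mu_b\rightharpoonup\mu_1$ as measures when $b\to1$. For $b=1$ we have the cubic equation with a point nonlinearity, which models a thin Kerr layer in a linear medium.

The problem is locally well-posed, by Genoud and Stuart \cite{GS} for $b<1$ and by Adami and Teta \cite{AT} for $b=1$. Solutions conserve
$$M[u]=\|u\|_{L^2}^2,\qquad E[u]=\frac12\|\partial_xu\|_{L^2}^2-\frac{P_b[u]}{2\sigma+2},\qquad\text{where } P_b[u]=\int|u|^{2\sigma+2}\,d\mu_b .$$
The scaling $u\mapsto\lambda^{1/2}u(\lambda x,\lambda^2t)$ preserves both the equation and the mass. The ground state $Q=Q_b$ is the positive even $H^1$ solution of
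\begin{equation}\label{ground}
Q''-Q+\mu_b|Q|^{2\sigma}Q=0 .
\end{equation}
In particular $Q_1=e^{-|x|}$. Solutions with $M[u_0]<M[Q]$ are global, and blow-up can occur when $M[u_0]=M[Q]$; see Genoud \cite{Ge} and Holmer and Liu \cite{HL}.

A blow-up solution concentrates \emph{at least} the mass of $Q$. This goes back to Merle and Tsutsumi \cite{MT} for the NLS equation ($b=0$). It is due to Campos and Cardoso \cite{CC} for the INLS equation, and to \cite{HL} for $b=1$. The \emph{mass quantization problem} asks for the exact amount. One expects it to be a sum of masses of solitary waves and, more precisely, that the solution resolves into shrinking solitary waves and a remainder that converges in $L^2$.

For the NLS equation, Merle and Rapha\"el \cite{MR1,MR2,MR3} proved this when the mass is slightly larger than $M[Q]$, under a spectral property that they established in dimension one. For large mass, Kwak and Kwon \cite{KwK} recently obtained bounds on the blow-up rate, and the preprint \cite{MD} decomposes the limit of $|u(t)|^2$ into point masses and a residual density. As far as we know, the values of the point masses have been identified for large data only for Schr\"odinger equations with a self-dual structure. These are the equivariant Chern--Simons--Schr\"odinger equation (Kim, Kwon and Oh \cite{KKO}) and the integrable Calogero--Moser equation (Kim and Kwon \cite{KK}). For \eqref{PVI}, the classification results we know of concern the minimal mass $M[u_0]=M[Q]$; see Combet and Genoud \cite{CG}, Liu \cite{Liu} and \cite{HL}. The last paper also shows that, for $b=1$ and slightly larger mass, blow-up solutions stay close to $Q$ up to symmetries.

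Our main result gives quantization for large data, without symmetry or decay assumptions. We write
$$Q_{\lambda,\gamma}(x)=e^{i\gamma}\lambda^{-1/2}Q(x/\lambda).$$

\begin{thm}\label{quant}
There is an absolute constant $c_0>0$ with the following property. Let $0<b\le1$, and let $u_0\in H^1(\R)$ satisfy
\begin{equation}\label{size}
(1-b)M[u_0]\le c_0M[Q].
\end{equation}
Suppose that the solution of \eqref{PVI} blows up at a finite time $T^*$, and put $\lambda(t)=\|Q'\|_{L^2}/\|\partial_xu(t)\|_{L^2}$. Then $\lambda(t)=o(\sqrt{T^*-t})$, and there are $u^*\in L^2(\R)$ and $\gamma(t)\in\R$ such that
\begin{equation}\label{resol}
u(t)-Q_{\lambda(t),\gamma(t)}\to u^*\quad\text{in } L^2(\R),\quad\text{as } t\to T^*.
\end{equation}
In particular, $|u(t)|^2\rightharpoonup M[Q]\,\delta_0+|u^*|^2$ as measures.
\end{thm}

As in \cite{KKO}, the pseudo-conformal symmetry turns this into a description of global solutions. No bound on their $H^1$ norm is assumed.

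\begin{thm}\label{global}
Let $0<b\le1$, and let $u_0\in H^1(\R)$ satisfy \eqref{size} and $xu_0\in L^2(\R)$. If the solution of \eqref{PVI} exists for all $t\ge0$, then there is $u_+\in L^2(\R)$ such that, in $L^2(\R)$ as $t\to\infty$, either
$$u(t)-e^{it\partial_x^2}u_+\to0\qquad\text{or}\qquad u(t)-Q_{\lambda(t),\gamma(t)}-e^{it\partial_x^2}u_+\to0,$$
for some $\gamma(t)\in\R$ and $0<\lambda(t)=o(\sqrt t)$.
\end{thm}

\begin{rem}
For $b=1$, condition \eqref{size} is empty and both theorems hold for every mass. For $b<1$, they allow $c_0/(1-b)$ times the ground state mass. This order is optimal: Theorem \ref{quant} becomes false if $c_0$ is replaced by a large absolute constant (Section \ref{sharp}). On the other hand, $c_0$ comes from a compactness argument and is not explicit. When $b<1-c_0$, no blow-up solution satisfies \eqref{size}. We therefore obtain no quantization for small $b$, nor for the NLS equation.
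\end{rem}

One step of the proof needs no restriction on $b$ or on the mass. For the NLS equation, results of this kind are in \cite{MR2,KwK}.

\begin{thm}\label{noself}
Let $0<b\le1$. Every $H^1$ solution of \eqref{PVI} that blows up at a finite time $T^*$ satisfies
$$\limsup_{t\to T^*}\sqrt{T^*-t}\,\|\partial_xu(t)\|_{L^2}=\infty .$$
\end{thm}

Our starting point is the method by which Cardoso, Farah and Guzm\'an \cite{CFG} proved concentration of the critical norm for the intercritical INLS equation. They rescale the solution so that its gradient has norm one and its energy tends to zero. A compact weighted embedding then gives a nonzero weak limit of nonpositive energy, with no profile decomposition.

We observe that this compactness survives when $b\to1$ and the mass tends to infinity, as long as $(1-b)M\to0$. We apply it to long pieces of trajectories instead of single time slices. The limit solves the equation with $b=1$ for all times and has nonpositive energy, although its mass may be infinite. Continuation to complex times shows that it is a solitary wave. Hence a large solution comes close to $Q$ in the gradient norm. A local virial estimate then shows that the rest of the mass lies at frequencies too low to reach the origin before $T^*$. A final use of the argument of \cite{CFG} gives \eqref{resol} for continuous time.

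Several other ideas are borrowed. The reduction of a blow-up problem to a Liouville theorem is due to Martel and Merle \cite{MM}. Time spectra of limiting trajectories were used for point nonlinearities by Komech and Komech \cite{Ko}, and complex analysis of one-sided spectra appears in the work of Costin, Costin, Lebowitz and Rokhlenko \cite{CCLR} on linear point interactions. Radiation is extracted as a weak limit as in Tao \cite{Tao}. A different approximation of point nonlinearities is studied in \cite{CFNT}. The local virial estimate and its orthogonality conditions are adapted from \cite{MR1}, with the difference that our remainder is not small in $L^2$. The proof of Theorem \ref{noself} is a Carleman argument in the tradition of \cite{FH,EKPV}. We also use the doubling argument of Pol\'a\v cik, Quittner and Souplet \cite{PQS}.

Section \ref{prelim} fixes the notation and proves the compactness statements. Section \ref{liou} contains the Liouville theorem, and Section \ref{near} the analysis near $Q$. Theorem \ref{noself} is proved in Section \ref{selfs}, and Theorems \ref{quant} and \ref{global} in Section \ref{main}. Section \ref{sharp} discusses the optimality of \eqref{size}.

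\section{Notation and Preliminaries}\label{prelim}
We put $\nu=1-b$, so that $\sigma=1+\nu$ and $\mu_b([-R,R])=2R^\nu$. We write $\|\cdot\|$ for the $L^2(\R)$ norm, and
$$\langle f,g\rangle=\int f\bar g,\qquad \hat f(\xi)=\int e^{-ix\xi}f(x)\,dx,\qquad \Lambda f=\tfrac12f+xf'.$$
The operator $\Lambda$ is antisymmetric. For a solution $u$ we set $D(t)=\|\partial_xu(t)\|$. Let
$$X=\{f\in H^1_{\rm loc}(\R);\ f'\in L^2\},\qquad \|f\|_X^2=|f(0)|^2+\|f'\|^2 .$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{point}
|f(x)|\le(1+|x|)^{1/2}\|f\|_X .
\end{equation}

We use the following known facts. See \cite{GS,Ge,CG} for $b<1$ and \cite{AT,HL} for $b=1$.
\begin{itemize}
\item[(A)] Each $u_0\in H^1$ generates a unique maximal solution in $C(I;H^1)\cap C^1(I;H^{-1})$, which conserves $M$ and $E$. For fixed $b$, bounded sets of data give solutions that exist and are bounded in $H^1$ on a common time interval. By scaling, $T^*<\infty$ implies $D(t)\ge c(T^*-t)^{-1/2}$ for $t$ near $T^*$.
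\item[(B)] One has $E[Q]=0$ and, for all $f\in H^1$,
\begin{equation}\label{GN}
P_b[f]\le(\sigma+1)\left(\frac{M[f]}{M[Q]}\right)^{\sigma}\|f'\|^2 .
\end{equation}
If $M[f]=M[Q]$ and $E[f]=0$, then $f=Q_{\lambda,\gamma}$ for some $\lambda,\gamma$.
\item[(C)] If $xu_0\in L^2$ and $u$ exists for all $t\ge0$, then the relation
\begin{equation}\label{pc}
u(x,t)=t^{-1/2}e^{ix^2/4t}\,\tilde u(x/t,-1/t)
\end{equation}
defines an $H^1$ solution $\tilde u$ on $[-1,0)$ with the same mass.
\end{itemize}
Uniqueness also holds among distributional solutions in $L^\infty(I;H^1)$. Indeed, $\int|u(t)|^{2\sigma}d\mu_b$ is bounded for such solutions. By the dispersive estimate, the difference $w$ of two of them with the same data satisfies $\|w(t)\|_{L^\infty}\le C\int_0^t(t-s)^{-1/2}\|w(s)\|_{L^\infty}ds$, so $w=0$.

Part (i) of the next lemma is the compact embedding of \cite{GS,CFG} in our setting. Parts (ii) and (iii) are its uniform version.

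\begin{lemma}\label{compact}
\begin{itemize}
\item[(i)] If $b$ is fixed and $f_n\rightharpoonup f$ in $H^1$, then $P_b[f_n]\to P_b[f]$.
\item[(ii)] If $f\in H^1$ and $\nu M[f]\le1$, then
$\displaystyle\int_{|x|>1}|f|^{2\sigma+2}d\mu_b\le4\nu M[f]\,\|f\|_X^2 .$
\item[(iii)] Let $f_n\in H^1$ be bounded in $X$ and converge locally uniformly to $f$. If $(1-b_n)(1+M[f_n])\to0$, then $P_{b_n}[f_n]\to2|f(0)|^4$.
\end{itemize}
\end{lemma}
\begin{proof}
In (i), the convergence is uniform on $[-R,R]$, and the integrals over $|x|>R$ are $O(R^{-b})$. For (ii), let $|x|>1$ and $\nu>0$. By \eqref{point} and $\|f\|_{L^\infty}^4\le M[f]\|f'\|^2$,
$$|x|^{-b}|f|^{2\sigma}=\left(|f|^2/|x|\right)^b\left(|f|^4\right)^\nu\le2M[f]^\nu\|f\|_X^2 .$$
Here $M[f]^\nu\le\nu^{-\nu}\le2$. Multiply by $\nu|f|^2$ and integrate. Finally, (iii) follows from (ii) and the convergence $\mu_{b_n}\rightharpoonup2\delta_0$ on $[-1,1]$.
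\end{proof}

\begin{lemma}\label{limits}
Suppose that $b_n=b$ for all $n$, or that $b_n\to b=1$. Let $u_n$ be continuous distributional solutions of the equation with parameter $b_n$, bounded in $L^\infty(I;X)$. Then a subsequence converges locally uniformly on $\R\times I$ to a distributional solution $U$ with parameter $b$. Moreover, $\partial_xu_n(t)\rightharpoonup\partial_xU(t)$ in $L^2$ for every $t\in I$.
\end{lemma}
\begin{proof}
The $u_n$ are locally uniformly bounded and uniformly $\frac12$-H\"older in $x$. By the equation, $\langle u_n(t),\varphi\rangle$ is uniformly Lipschitz in $t$ for each $\varphi\in C_c^\infty(\R)$. So the $u_n$ are equicontinuous on compact sets, and the Arzel\`a--Ascoli theorem applies. The nonlinear term passes to the limit because $\mu_{b_n}\rightharpoonup\mu_b$.
\end{proof}

\begin{lemma}\label{Qb}
As $b\to1$, $Q_b\to Q_1$ in $H^1$. In particular, $M[Q_b]\to1$. Each of the functions $\varphi=Q_b$, $\Lambda Q_b$, $\Lambda^2Q_b$, $x^2Q_b$ converges uniformly to its analogue for $b=1$, and satisfies $|\varphi|+|\varphi'|\le Ce^{-|x|/4}$ uniformly for $b$ near $1$.
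\end{lemma}
\begin{proof}
Equation \eqref{ground} and $E[Q_b]=0$ give $\|Q_b\|_{H^1}^2=P_b[Q_b]=\frac{\sigma+1}{\sigma}M[Q_b]$. Taking $f=Q_1$ in \eqref{GN} yields $\limsup M[Q_b]\le1$. The uniform bound $P_b[f]\le C\|f\|_{H^1}^{2\sigma+2}$ yields $P_b[Q_b]\ge c>0$. By Lemma \ref{compact}(iii), any weak limit $V\geq 0$ satisfies $V(0)>0$ and $V''-V+2V(0)^3\delta_0=0$. Hence $V=Q_1$. The convergence is strong because $P_b[Q_b]\to2=\|Q_1\|_{H^1}^2$.

For $|x|\ge1$ and $b$ near $1$ we have $\mu_bQ_b^{2\sigma}\le C\nu\le\frac34$, so $Q_b\le Ce^{-|x|/2}$ by the maximum principle. Integrating \eqref{ground} from $x\neq0$ to $\pm\infty$ gives the same bound for $Q_b'$, as well as $Q_b'(x)\to Q_1'(x)$. The remaining claims follow from
$$xQ_b''=xQ_b-\nu\sgn(x)|x|^\nu Q_b^{2\sigma+1},\qquad \Lambda^2Q_b=\tfrac14Q_b+2xQ_b'+x^2Q_b''.\qedhere$$
\end{proof}

\section{A Liouville theorem}\label{liou}
Let $\mathcal K$ be the set of continuous functions $U:\R^2\to\C$ such that $U(t)\in X$ for all $t$, the trace $q(t)=U(0,t)$ is bounded, and
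\begin{gather}
i\partial_tU+\partial_x^2U+2f(t)\delta_0=0\quad\text{in distributions},\qquad f=|q|^2q,\label{delta}\\
\|\partial_xU(t)\|\le|q(t)|^2\quad\text{for all } t\in\R.\label{neg}
\end{gather}
Inequality \eqref{neg} says that the energy is nonpositive. Elements of $\mathcal K$ belong to $L^\infty(\R;X)$, but we do not assume that they have finite mass.

\begin{prop}\label{Liouville}
Every $U\in\mathcal K$ has the form $U(x,t)=c\,e^{i|c|^4t-|c|^2|x|}$ with $c\in\C$.
\end{prop}

\subsection{Solutions without radiation}
Let $\mathcal T_\omega$ be the set of Schwartz functions $\chi(t)$ with $\hat\chi\in C_c^\infty((-\infty,\omega))$. In this section $*$ denotes convolution in time. We say that $g$ \emph{has spectrum in} $[\omega,\infty)$ if $\chi*g=0$ for all $\chi\in\mathcal T_\omega$. For a bounded continuous $g(t)$, this holds if and only if $e^{-i\omega t}g$ is the boundary value of a function in $H^\infty(\C_+)$, which is then its Poisson integral. For Hardy spaces on the upper half-plane $\C_+$ we refer to \cite[Chapter II]{Ga}.

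\begin{lemma}\label{Dir}
Let $V\in L^\infty(\R;X)$ be continuous and even in $x$, with spectrum in $[0,\infty)$. If $i\partial_tV+\partial_x^2V=0$ for $x\ne0$ and $V(0,\cdot)=0$, then $V=0$.
\end{lemma}
\begin{proof}
After mollifying in time we may assume that $\partial_tV$ is continuous, so that $V(t)\in C^2([0,\infty))$. Then $\sgn(x)V$ is $C^1$ in $x$ and solves the free equation on $\R^2$. Its $x$-derivative is therefore $e^{it\partial_x^2}\varphi$ for some $\varphi\in L^2$. The spectral assumption gives $\hat\chi(-\xi^2)\hat\varphi(\xi)=0$ for all $\chi\in\mathcal T_0$. Hence $\varphi=0$ and $V=0$.
\end{proof}

Let $U\in\mathcal K$ and $\hat\varphi\in C_c^\infty(\R\setminus\{0\})$. From \eqref{delta},
\begin{equation}\label{rad}
\frac{d}{dt}\langle\partial_xU(t),e^{it\partial_x^2}\varphi\rangle=f(t)k_\varphi(t),\qquad k_\varphi(t)=-\frac1\pi\int\xi e^{it\xi^2}\overline{\hat\varphi(\xi)}\,d\xi .
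\end{equation}
Since $k_\varphi$ is a Schwartz function and such $\varphi$ are dense in $L^2$, the function $e^{-it\partial_x^2}\partial_xU(t)$ has weak limits $w_\pm\in L^2$ as $t\to\pm\infty$.

\begin{lemma}\label{nonrad}
The conclusion of Proposition \ref{Liouville} holds if $w_+=w_-=0$.
\end{lemma}
\begin{proof}
Suppose first that $q(t_0)=0$ for some $t_0$. Then $U(t_0)=0$ by \eqref{neg}. Duhamel's formula gives $|q(t)|\le C\big|\int_{t_0}^t|t-s|^{-1/2}|q(s)|\,ds\big|$, so $q=0$ and $U=0$. From now on we assume that $q$ has no real zero.

\medskip\noindent\textbf{Step 1.} \emph{$U$ is even in $x$, and $U$ and $f$ have spectrum in $[0,\infty)$.}
The odd part of $U$ solves the free equation. Its derivative vanishes because $w_+=0$, so $U$ is even.

Let $\chi\in\mathcal T_0$. The substitution $\omega=-\xi^2$ shows that each function $t\mapsto\chi(t_0-t)$ is of the form $k_\varphi$. Integrating \eqref{rad} over $\R$, we get $\chi*f=0$. Thus $V=\chi*U$ solves the free equation, and
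$$e^{-it\partial_x^2}\partial_xV(t)=\int\chi(s)e^{-is\partial_x^2}\left[e^{-i(t-s)\partial_x^2}\partial_xU(t-s)\right]ds$$
is independent of $t$. It tends weakly to zero as $t\to\infty$. So $\partial_xV=0$, and $V$ is constant by the equation. Choose $\tilde\chi\in\mathcal T_0$ with $\tilde\chi*\chi=\chi$. Since $\int\tilde\chi=0$, we obtain $V=\tilde\chi*V=0$.

\medskip\noindent\textbf{Step 2.} \emph{Meromorphic continuation.}
By Step 1, the Poisson integrals of $q$, $f$ and $U(x,\cdot)$ are bounded and holomorphic in $\C_+$, and continuous up to $\R$. We denote them by the same letters. The function $f/q^2$ is meromorphic in $\C_+$, is continuous near $\R$, and equals $\bar q$ on $\R$. By Morera's theorem, the formula
$$q(z)=\overline{(f/q^2)(\bar z)},\qquad \im z<0,$$
extends $q$ meromorphically to $\C$, with poles only in $\im z<0$. Put $q^*(z)=\overline{q(\bar z)}$. Then $q^2q^*$ is a meromorphic extension of $f$, and each of its poles is a pole of $q$.

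\medskip\noindent\textbf{Step 3.} \emph{$q$ is entire.}
Otherwise, let $t_0+iy_0$, with $y_0<0$, be the highest pole on some vertical line. The function $V(x,y)=U(x,t_0+iy)$, $y>0$, is $O((1+|x|)^{1/2})$. Taking Poisson integrals in \eqref{delta}, we find that it solves
$$-\partial_yV=\partial_x^2V+2f(t_0+iy)\delta_0 .$$
This is a heat equation in the time $1-y$. Duhamel's formula at $x=0$ gives
\begin{equation}\label{Abel}
q(t_0+iy)=\left[e^{(1-y)\partial_x^2}V(\cdot,1)\right](0)+\frac1{\sqrt\pi}\int_y^1\frac{f(t_0+ir)}{\sqrt{r-y}}\,dr,\qquad 0<y<1 .
\end{equation}
The first term on the right is real analytic on $(-\infty,1)$. The second is real analytic on $(y_0,1)$, as the substitution $r=y+\theta(1-y)$ shows. Hence \eqref{Abel} holds on $(y_0,1)$.

Let $y\downarrow y_0$. If $f$ is regular at $t_0+iy_0$, the right side stays bounded, which is impossible. Otherwise $f(t_0+ir)\sim a(r-y_0)^{-j}$ with $a\ne0$ and an integer $j\ge1$. By dominated convergence,
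$$(y-y_0)^{j-\frac12}\int_y^1\frac{f(t_0+ir)}{\sqrt{r-y}}\,dr\to a\int_1^\infty\frac{d\rho}{\rho^j\sqrt{\rho-1}}\ne0 .$$
The pole of $q$ would then have order $j-\frac12$, which is not an integer.

\medskip\noindent\textbf{Step 4.} \emph{Conclusion.}
Since $q$ is continuous and has no zero on $\R$, its canonical factorization in $H^\infty(\C_+)$ is $q=e^{i\omega z}BO$. Here $\omega\ge0$, $B$ is a Blaschke product, and $O$ is outer. In particular, $q$ has spectrum in $[\omega,\infty)$. For $\chi\in\mathcal T_\omega$, Lemma \ref{Dir} gives $\chi*U=0$, and then $\chi*f=0$ by \eqref{delta}. Therefore $e^{-i\omega z}f\in H^\infty(\C_+)$.

By Step 3, $f/q=qq^*$ is entire. So $B$ divides $e^{-i\omega z}f$, and the quotient $Oqq^*$ belongs to $H^\infty(\C_+)$. On $\R$ its modulus is at most $\|q\|_{L^\infty}^2|O|$. As $O$ is outer, the same bound holds in $\C_+$. Thus $qq^*$ is bounded in $\C_+$ and, by symmetry, in $\C$. It is a nonzero constant. It follows that $q$ has no zeros and that $|q|$ is constant on $\R$, so $q=ce^{i\omega z}$.

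Lemma \ref{Dir} now gives $U=ce^{i\omega t-\sqrt\omega|x|}$, and \eqref{delta} forces $\sqrt\omega=|c|^2$.
\end{proof}

\subsection{Solutions of nonpositive energy}
\begin{proof}[Proof of Proposition \ref{Liouville}]
We show that $w_+=0$; the proof that $w_-=0$ is the same. By Lemma \ref{limits}, there are $t_n\to\infty$ such that $U(\cdot,t_n+\cdot)$ converges to some $\tilde U\in\mathcal K$. Applying \eqref{rad} to these translates, we get
$$\left|\langle\partial_xU(t_n+t),e^{it\partial_x^2}\varphi\rangle-\langle e^{it_n\partial_x^2}w_\pm,\varphi\rangle\right|\le C_\varphi|t|^{-1}\qquad\text{for }\pm t\ge1 .$$
Since $e^{it_n\partial_x^2}w_\pm\rightharpoonup0$, letting $n\to\infty$ shows that $\tilde U$ satisfies the hypothesis of Lemma \ref{nonrad}. Its explicit form and \eqref{neg} give
$$\|\partial_x\tilde U(0)\|=|\tilde U(0,0)|^2=\lim|q(t_n)|^2\ge\limsup\|\partial_xU(t_n)\| .$$
So $\partial_xU(t_n)$ converges strongly in $L^2$, and hence $e^{-it_n\partial_x^2}\partial_xU(t_n)\rightharpoonup0$. Thus $w_+=0$, and Lemma \ref{nonrad} applies to $U$.
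\end{proof}

The uniform compactness carries this over to \eqref{PVI}.

\begin{coro}\label{close}
For every $\eta>0$ there is $\alpha>0$ such that the following holds. Let $u$ be an $H^1$ solution on $[-1/\alpha,1/\alpha]$ with
$$\nu(1+M[u])\le\alpha,\qquad|E[u]|\le\alpha,\qquad D(0)=1,\qquad\sup_tD(t)\le4 .$$
Then $\|u(0)-e^{i\gamma}Q_1\|_X\le\eta$ for some $\gamma\in\R$.
\end{coro}
\begin{proof}
Consider solutions $u_n$ with parameters $b_n$ and $\alpha_n\to0$. By conservation of energy, $P_{b_n}[u_n(t)]$ is bounded. Since $\mu_{b_n}([-1,1])=2$, so is $\min_{[-1,1]}|u_n(t)|$, and therefore so is $\|u_n(t)\|_X$. By Lemma \ref{limits} and a diagonal argument, a subsequence converges to a solution $U$ of \eqref{delta} on $\R^2$. Lemma \ref{compact}(iii) gives, for every $t$,
$$\|\partial_xu_n(t)\|^2=2E[u_n]+\frac{P_{b_n}[u_n(t)]}{\sigma_n+1}\to|U(0,t)|^4 .$$
Hence $U\in\mathcal K$ and $|U(0,0)|=1$. By Proposition \ref{Liouville}, $U(0)=e^{i\gamma}Q_1$. As $\|Q_1'\|=1=\|\partial_xu_n(0)\|$, the convergence of $u_n(0)$ is strong in $X$.
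\end{proof}

\section{Dynamics near the ground state}\label{near}
In this section we give Corollary \ref{close} a rate, at the cost of choosing the time.

\begin{prop}\label{rate}
There are absolute constants $\alpha_0,A>0$ such that the following holds. Let $u$ be an $H^1$ solution on $[-S,S]$ with
$$\nu(1+M[u])\le\alpha_0,\qquad|E[u]|\le\alpha_0,\qquad S\ge1/\alpha_0,\qquad D(0)=1,\qquad\sup_tD(t)\le2 .$$
Then there are $t\in[-S,S]$, $\lambda\in[\frac13,3]$ and $\gamma\in\R$ such that
$$\left\|e^{-i\gamma}\lambda^{1/2}u(\lambda\,\cdot,t)-Q_b\right\|_X\le A\left(S^{-1}+|E[u]|^{1/2}\right).$$
\end{prop}

We begin with the analogue of the spectral property of \cite{MR1}. For $\eps=\eps_1+i\eps_2\in X$, with $\eps_1,\eps_2$ real, put
$$H_b(\eps)=\|\eps'\|^2+\int\left(\sigma Q^{2\sigma-1}\Lambda Q-Q^{2\sigma}\right)\left((2\sigma+1)\eps_1^2+\eps_2^2\right)d\mu_b .$$

\begin{lemma}\label{spec}
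There are $c,C>0$ such that, for all $b$ close to $1$ and all $\eps\in X$,
$$H_b(\eps)\ge c\|\eps\|_X^2-C\left(\langle\eps_1,Q\rangle^2+\langle\eps_2,\Lambda Q\rangle^2+\langle\eps_2,\Lambda^2Q\rangle^2\right).$$
\end{lemma}
\begin{proof}
For $b=1$ we have $\Lambda Q=(\frac12-|y|)e^{-|y|}$, $\Lambda^2Q=(\frac14-2|y|+y^2)e^{-|y|}$, and
$$H_1(\eps)=\|\eps'\|^2-3\eps_1(0)^2-\eps_2(0)^2 .$$
If $\psi$ is a polynomial times $e^{-y}$ with $\psi(0)=1$, then
$$2\eps_j(0)=-\int\sgn(y)\psi(|y|)\eps_j'\,dy-\int\psi'(|y|)\eps_j\,dy .$$
For $j=1$ take $\psi=e^{-y}$. For $j=2$ take $\psi=(1+3y-2y^2)e^{-y}$, which satisfies $\int_0^\infty\psi^2=\frac74$ and $\psi'(|y|)=3\Lambda Q+2\Lambda^2Q$. We obtain
$$|\eps_1(0)|\le\tfrac12\|\eps_1'\|+\tfrac12|\langle\eps_1,Q\rangle|,\qquad|\eps_2(0)|\le\sqrt{\tfrac78}\,\|\eps_2'\|+\tfrac12|\langle\eps_2,3\Lambda Q+2\Lambda^2Q\rangle| .$$
Since $\frac34<1$ and $\frac78<1$, the case $b=1$ follows.

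We have $|\eps(y)-\eps(0)|\le|y|^{1/2}\|\eps\|_X$, $\int_{-1}^1|y|^{1/2}d\mu_b\le4\nu$, and $\mu_b\le\nu$ on $|y|>1$. Together with \eqref{point} and Lemma \ref{Qb}, this gives $|H_b(\eps)-H_1(\eps)|\le o(1)\|\eps\|_X^2$ as $b\to1$. The three linear forms converge in the dual norm of $X$, by Lemma \ref{Qb}. So the inequality persists for $b$ near $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rate}]
All constants in this proof are absolute, and $o(1)$ denotes a quantity that tends to zero with $\alpha_0$, uniformly in $u$, $b$ and $t$. We write $E=E[u]$.

\medskip\noindent\textbf{Step 1.} \emph{Modulation.}
Let $I=[t_-,t_+]$ be the largest subinterval of $[-S/2,S/2]$ containing $0$ on which $D\ge\frac12$. For each $t\in I$, Corollary \ref{close} applies to the solution centered at time $t$ and rescaled by $1/D(t)$. So $u(t)$, after this rescaling and a change of phase, is within $o(1)$ of $Q_1$ and of $Q=Q_b$ in $X$. We write
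$$u(x,t)=e^{i\gamma(t)}\lambda(t)^{-1/2}(Q+\eps)(x/\lambda(t),t)$$
and impose
\begin{equation}\label{orth}
\langle\eps_1,\Lambda Q\rangle=\langle\eps_2,\Lambda^2Q\rangle=0 .
\end{equation}
The Jacobian matrix of these two expressions with respect to $(\log\lambda,\gamma)$ is $\|\Lambda Q\|^2\,\mathrm{Id}+O(\|\eps\|_X)$, uniformly in $b$ by Lemma \ref{Qb}. They are $C^1$ in $t$ because $u\in C^1(I;H^{-1})$. The implicit function theorem yields $C^1$ functions $\lambda,\gamma$ on $I$ such that \eqref{orth} holds and
$$\lambda(t)D(t)=1+o(1),\qquad\|\eps(t)\|_X=o(1).$$
In particular $\frac13\le\lambda\le3$.

Let $ds=dt/\lambda^2$, $\ell=\lambda_s/\lambda$ and $g=\gamma_s-1$. The equation becomes
\begin{align}
\partial_s\eps_1&=L_-\eps_2+\ell\Lambda(Q+\eps_1)+g\eps_2-\mu_bF_2,\label{e1}\\
\partial_s\eps_2&=-L_+\eps_1+\ell\Lambda\eps_2-g(Q+\eps_1)+\mu_bF_1,\label{e2}
\end{align}
where $L_+=-\partial_y^2+1-(2\sigma+1)\mu_bQ^{2\sigma}$, $L_-=-\partial_y^2+1-\mu_bQ^{2\sigma}$, and
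$$F_1+iF_2=|Q+\eps|^{2\sigma}(Q+\eps)-Q^{2\sigma+1}-(2\sigma+1)Q^{2\sigma}\eps_1-iQ^{2\sigma}\eps_2 .$$
From \eqref{ground} and its scaling we have $L_+\Lambda Q=-2Q$ and $L_-(y^2Q)=-4\Lambda Q$. Since $2\sigma+1\ge3$, Taylor's formula and \eqref{point} give
\begin{equation}\label{Taylor}
\begin{gathered}
\int(|F_1|+|F_2|)e^{-|y|/4}d\mu_b\le C\|\eps\|_X^2,\\
\int\left|F_1-\sigma Q^{2\sigma-1}\left((2\sigma+1)\eps_1^2+\eps_2^2\right)\right|e^{-|y|/4}d\mu_b\le C\|\eps\|_X^3 .
\end{gathered}
\end{equation}
Pairing \eqref{e1} with $\Lambda Q$ and \eqref{e2} with $\Lambda^2Q$, and using \eqref{orth}, we find $|\ell|+|g|\le C\|\eps\|_X$.

\medskip\noindent\textbf{Step 2.} \emph{The local virial estimate.}
We expand $E[Q+\eps]=\lambda^2E$ to second order, using $E[Q]=0$ and \eqref{ground}. The remainder is at most
$$C\int\left(Q^{2\sigma-1}|\eps|^3+|\eps|^{2\sigma+2}\right)d\mu_b\le C\|\eps\|_X^3+C\nu M[\eps]\,\|\eps\|_X^2=o(1)\|\eps\|_X^2 .$$
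Here we used Lemma \ref{compact}(ii) and $\nu M[\eps]\le C\alpha_0$; this replaces smallness in $L^2$. Therefore
\begin{equation}\label{ener}
2\langle\eps_1,Q\rangle=\|\eps'\|^2-\int Q^{2\sigma}\left((2\sigma+1)\eps_1^2+\eps_2^2\right)d\mu_b-2\lambda^2E+o(1)\|\eps\|_X^2 .
\end{equation}
Let $J=\langle\eps_2,\Lambda Q\rangle$. When we pair \eqref{e2} with $\Lambda Q$, the terms containing $\ell$ and $g$ vanish by \eqref{orth}. So \eqref{Taylor} and \eqref{ener} yield
$$J_s=2\langle\eps_1,Q\rangle+\int F_1\Lambda Q\,d\mu_b=H_b(\eps)-2\lambda^2E+o(1)\|\eps\|_X^2 .$$
By \eqref{ener}, $\langle\eps_1,Q\rangle^2\le C\|\eps\|_X^4+C|E|$. Lemma \ref{spec} now gives
\begin{equation}\label{Js}
J_s\ge c_1\|\eps\|_X^2-C_1J^2-C|E| .
\end{equation}

Next put $\kappa=\|yQ\|^2=-\langle\Lambda Q,y^2Q\rangle=\frac12+o(1)$ and
$$Z=-\kappa\log\lambda-\langle\eps_1,y^2Q\rangle,\qquad Y=Je^{C_1Z/4}.$$
Then $|Z|\le C$ and $|Y|\le C\|\eps\|_X$. Pairing \eqref{e1} with $y^2Q$, we obtain
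\begin{equation}\label{Zs}
Z_s=4J+O(\|\eps\|_X^2).
\end{equation}
The exponential factor thus cancels the term $-C_1J^2$ in \eqref{Js}, and
$$Y_s\ge c_2\|\eps\|_X^2-C_2|E| .$$

\noindent\textbf{Step 3.} \emph{Conclusion.}
Suppose that $\|\eps\|_X\ge d:=A(S^{-1}+|E|^{1/2})$ throughout $I$. If $A$ is large, then
\begin{equation}\label{Ric}
Y_s\ge\tfrac12c_2\|\eps\|_X^2\ge c_3(Y^2+d^2).
\end{equation}
Integrating the derivative of $\arctan(Y/d)$, we get $t_+-t_-\le9\pi/(c_3d)<S/2$ for large $A$. By the definition of $I$, $D(t_\pm)=\frac12$. Hence
\begin{equation}\label{ends}
Z(t_\pm)=-\tfrac12\log2+o(1),\qquad Z(0)=o(1).
\end{equation}
On the other hand, \eqref{Ric} shows that $Y$ increases and that $\int_I\|\eps\|_X^2\,ds\le C\sup_I|Y|=o(1)$. If $J(0)\ge0$, then $J\ge0$ on $[0,t_+]$, and \eqref{Zs} gives $Z(t_+)\ge Z(0)-o(1)$. If $J(0)\le0$, then $J\le0$ on $[t_-,0]$, and $Z(t_-)\ge Z(0)-o(1)$. Both contradict \eqref{ends} when $\alpha_0$ is small.
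\end{proof}

\section{Nonexistence of self-similar blow-up}\label{selfs}
In Sections \ref{selfs} and \ref{main}, constants may depend on $b$ and on the solution. We start with a Carleman estimate for the operator $\mathcal P=i\partial_s+\partial_y^2+y^2/16$.

\begin{lemma}\label{Carl}
Let $\phi(y)$ be smooth and real, with $e^\phi$ convex. Put
$$m_\phi=\tfrac14y\phi'+4(\phi')^2\phi''-(\phi'')^2-2\phi'\phi'''-\phi''''.$$
If $G\in L^2(\R^2)$ has compact support and $\mathcal PG\in L^2(\R^2)$, then
$$\iint m_\phi e^{2\phi}|G|^2\,dy\,ds\le\iint e^{2\phi}|\mathcal PG|^2\,dy\,ds .$$
\end{lemma}
\begin{proof}
By mollification we may take $G$ smooth. With $g=e^\phi G$ we have $e^\phi\mathcal PG=\mathcal Ag+\mathcal Bg$, where $\mathcal A=\mathcal P+(\phi')^2$ and $\mathcal B=-2\phi'\partial_y-\phi''$. Integration by parts gives
\begin{align*}
\iint|\mathcal Bg|^2&=\iint4(\phi')^2|g_y|^2-\left((\phi'')^2+2\phi'\phi'''\right)|g|^2,\\
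2\re\iint\mathcal Ag\,\overline{\mathcal Bg}&=\iint4\phi''|g_y|^2+\left(\tfrac14y\phi'+4(\phi')^2\phi''-\phi''''\right)|g|^2 .
\end{align*}
Add these identities, and use $\phi''+(\phi')^2\ge0$ and $\iint|\mathcal Ag|^2\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noself}]
Let $\tau=T^*-t$ and suppose that $D(t)\le C\tau^{-1/2}$. Put
$$s=-\log\tau,\qquad v(y,s)=\tau^{1/4}u(\sqrt\tau\,y,t),\qquad w=e^{iy^2/8}v .$$
Then $v(s)$ is bounded in $H^1$. For $y\ne0$, a direct computation gives
$$\mathcal Pw=-Ww,\qquad 0\le W=\nu|y|^{-b}|v|^{2\sigma}\le C|y|^{-b}.$$

\noindent\textbf{Step 1.} \emph{Time averages.}
Fix a real $\theta\in C_c^\infty((1,2))$ with $\int\theta^2=1$, and let $\theta_n(s)=n^{-1/2}\theta(s/n)$. Along a subsequence, $\int\theta_n^2|v|^2ds$ converges weak-$*$ in $L^\infty(\R)$ to a function $\rho\ge0$, and $\int\theta_n^2|v_y|^2ds$ converges vaguely to a finite measure $\rho_1$.

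By (A), $\|v_y(s)\|\ge c$ for large $s$, while $E[v(s)]\to0$. So $P_b[v(s)]\ge c'>0$. By Lemma \ref{compact}(i), no sequence $v(s_n)$ with $s_n\to\infty$ tends weakly to zero. Hence $\liminf_{s\to\infty}\int|v|^2e^{-|y|}dy>0$, and $\rho\ne0$. We will show that $\rho=0$ on $(0,\infty)$. The negative half-line is treated in the same way, so this is a contradiction.

\medskip\noindent\textbf{Step 2.} \emph{Decay of $\rho$.}
For real $\chi\in C_c^\infty((0,\infty))$ we have $\frac{d}{dt}\|\chi u\|^2=4\im\int\chi\chi'\bar u\,\partial_xu$. So $\|\chi u(t)\|$ has a limit as $t\to T^*$, from which it differs by at most $C\|\chi'\|_{L^\infty}\sqrt\tau$. Let $\mathfrak m$ be a vague limit point of $|u(t)|^2dx$ as $t\to T^*$. Taking a cutoff at scale $R\sqrt\tau$, we get
$$\|v(s)\|_{L^2(R,2R)}\le\mathfrak m\big((0,3R\sqrt\tau\,]\big)^{1/2}+C/R .$$
The first term tends to zero as $s\to\infty$, because $\mathfrak m$ is finite. Therefore
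\begin{equation}\label{decay}
\int_R^{2R}\rho\,dy\le CR^{-2}\qquad\text{for all } R>0 .
\end{equation}

\noindent\textbf{Step 3.} \emph{The weight.}
Let $\psi(r)=\log\log(1+e^r)$. Then $e^\psi$ is convex, and
$$\frac{c}{1+r_+}\le\psi'(r)\le1,\qquad|\psi^{(j)}(r)|\le C\psi'(r)\min\{1,e^r\}\quad(j=2,3,4).$$
Fix $y_0>0$ and take $\phi(y)=\psi(k(y-R))$, with $k\geq1$. If $R$ is large in terms of $k$ and $y_0$, then for all $y\ge y_0$
$$m_\phi\ge k\psi'(k(y-R))\left(\frac y4-Ck^3\min\{1,e^{k(y-R)}\}\right)\ge\frac{c\,ky}{1+k(y-R)_+}.$$
The right side is at least $cky_0$ on $[y_0,R]$, and at least $c$ on $[R,\infty)$. Thus, for $k\ge k(y_0)$ and $R\ge R(k,y_0)$, we have $m_\phi\ge2W^2+c/2$ on $[y_0,\infty)$.

Apply Lemma \ref{Carl} to $G=\theta_n(s)\chi(y)w$, where $\chi\in C_c^\infty$ is real and supported in $[y_0,\infty)$. We have
$$\mathcal PG=-WG+i\theta_n'\chi w+\theta_n(2\chi'w_y+\chi''w),\qquad|w_y|\le|v_y|+|yv| .$$
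The term $WG$ is absorbed on the left, and $\int(\theta_n')^2\to0$. Letting $n\to\infty$, we obtain
\begin{equation}\label{avg}
\int e^{2\phi}\chi^2\rho\,dy\le C\int e^{2\phi}\left((\chi'')^2+y^2(\chi')^2\right)\rho\,dy+C\int e^{2\phi}(\chi')^2d\rho_1,
\end{equation}
with $C$ independent of $k$, $R$ and $\chi$.

Choose $\chi(y)=\chi_1(y/y_0)\left(1-\chi_1(\log y/\log L)\right)$, where $\chi_1$ is smooth, vanishes on $(-\infty,1]$, and equals $1$ on $[2,\infty)$. For $y\ge1$ we have $e^\phi\le C_{k,R}\,y$. By \eqref{decay}, the contribution of $[L,L^2]$ to the right side of \eqref{avg} is at most
$$\frac{C_{k,R}}{(\log L)^2}\left(\int_L^{L^2}y^2\rho\,dy+\rho_1(\R)\right)\le\frac{C_{k,R}}{\log L}.$$
Let $L\to\infty$. Since $\phi$ increases and $\phi'\ge ck$ on $[y_0,R]$,
$$\int_{3y_0}^\infty\rho\,dy\le C_{y_0}e^{2\phi(2y_0)-2\phi(3y_0)}\le C_{y_0}e^{-2cky_0}.$$
Letting $k\to\infty$ and then $y_0\to0$ finishes the proof.
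\end{proof}

\section{Mass quantization and soliton resolution}\label{main}
We first show that, away from the origin, low frequencies barely change in the time left before blow-up.

\begin{lemma}\label{frozen}
Let $\frac12<b\le1$, and let $u$ blow up at $T^*<\infty$. Then $u(t)$ has a weak limit $u^*$ in $L^2$ as $t\to T^*$. Moreover, if $R>0$ is small, $T^*-R^2\le t<T^*$, and $\varphi\in H^2$ is supported in $|x|\ge2R$, then
\begin{equation}\label{froz}
|\langle u^*-u(t),\varphi\rangle|\le C\left(\frac{T^*-t}{R^2}\right)^{b-\frac12}\left(\|\varphi\|+R^2\|\varphi''\|\right).
\end{equation}
\end{lemma}
\begin{proof}
It suffices to prove \eqref{froz} with $u(t')$, $t<t'<T^*$, in place of $u^*$, since $C_c^\infty(\R\setminus\{0\})$ is dense in $L^2$. Normalize $\|\varphi\|+R^2\|\varphi''\|=1$, so that $\|\varphi\|_{L^\infty}\le CR^{-1/2}$. Let $D_R(t)=\|\partial_xu(t)\|_{L^2(|x|>2R)}$ and $p=\frac32-b<1$. Since $|u|^2\le CD_R$ on $|x|>2R$, the equation gives
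\begin{equation}\label{dtest}
\left|\frac{d}{dt}\langle u,\varphi\rangle\right|\le CR^{-2}+C\nu R^{p-2}D_R^p .
\end{equation}
This settles the case $b=1$.

For $b<1$ we estimate $D_R$ by a localized virial argument, as in Ogawa and Tsutsumi \cite{OT} and Cardoso and Farah \cite{CF}. Choose a smooth even $\zeta\ge0$ that vanishes on $[0,1]$ and is nondecreasing on $[1,2]$, with $\zeta\ge1$ on $[2,\infty)$, $\zeta^2=2$ on $[3,\infty)$, and $\int_0^3\zeta^2=6$. Put $\zeta_R=\zeta(\cdot/R)$, and define $a$ by $a''=2-\zeta_R^2$ and $a(0)=a'(0)=0$. Then
$$|a|\le CR^2,\qquad|a''''|\le CR^{-2},\qquad0\le2-a'(x)/x\le C\zeta_R^2 .$$
The virial identity (see \cite{Di,CF}) for $\mathcal V(t)=\int a|u|^2$ reads
$$\mathcal V''=16E[u]-4\|\zeta_R\partial_xu\|^2-\int a''''|u|^2+\frac2{\sigma+1}\int\left(\sigma\zeta_R^2+b\Big(2-\frac{a'}x\Big)\right)|u|^{2\sigma+2}d\mu_b .$$
Since $\sigma=2-b<2$, the last term is at most
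$$CR^{-b}\left\|\zeta_R|u|^2\right\|_{L^\infty}^\sigma\le CR^{-b}\left(\|\zeta_R\partial_xu\|+R^{-1}\right)^\sigma\le\|\zeta_R\partial_xu\|^2+CR^{-2}.$$
So $\mathcal V''+3D_R^2\le CR^{-2}$, while $|\mathcal V|\le CR^2$. By the mean value theorem, $|\mathcal V'(t_0)|\le C$ for some $t_0\in[T^*-2R^2,T^*-R^2]$. Taylor's formula at $t_0$ then gives
$$\int_{T^*-R^2}^{T^*}(T^*-s)D_R(s)^2\,ds\le CR^2 .$$
By H\"older's inequality and $p<1$, we get $\int_t^{T^*}D_R^p\le CR^p(T^*-t)^{1-p}$. It remains to integrate \eqref{dtest}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}]
Blow-up requires $M[u_0]\ge M[Q]$, so \eqref{size} implies $\nu\le c_0$. If $c_0$ is small, then $b>\frac12$, and $M[Q]\le2$ by Lemma \ref{Qb}. Thus $\nu(1+M[u_0])\le3c_0\le\alpha_0$. Let $u^*$ be given by Lemma \ref{frozen}, and put $m=M[u_0]-M[Q]\ge0$.

\medskip\noindent\textbf{Step 1.} \emph{Choice of times.}
By Theorem \ref{noself}, there are $t_n'\to T^*$ such that $A_n:=\sqrt{\tau_n}\,D(t_n')\to\infty$, where $\tau_n=T^*-t_n'$. Let $I_n(t)$ be the closed interval with center $t$ and radius $\tau_nD(t_n')/(4D(t))$.

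Start from $t=t_n'$. If $I_n(t)$ contains a time at which $D>2D(t)$, move to that time and repeat. The radius is at least halved at each step, so all the intervals lie in $[t_n'-\tau_n/2,t_n'+\tau_n/2]$, where $D$ is bounded. The process therefore stops at a time $t_n$ such that
$$D_n:=D(t_n)\ge D(t_n'),\qquad D\le2D_n\ \text{ on } I_n(t_n).$$

The solution $D_n^{-1/2}u(x/D_n,t_n+t/D_n^2)$ has energy $E[u_0]/D_n^2$. For large $n$ it satisfies the hypotheses of Proposition \ref{rate}, with $S=\frac14\tau_nD(t_n')D_n\ge\frac14A_n^2$. We obtain $\bar t_n\in I_n(t_n)$, $\lambda_n\in[\frac1{3D_n},\frac3{D_n}]$ and $\gamma_n\in\R$ such that
$$u(\bar t_n)=Q_{\lambda_n,\gamma_n}+r_n,\qquad r_n=e^{i\gamma_n}\lambda_n^{-1/2}\eps_n(\cdot/\lambda_n),$$
and
\begin{equation}\label{low}
\omega_n:=\frac{\|\eps_n\|_X}{\lambda_n}\le C\left(\frac1{A_n\sqrt{\tau_n}}+|E[u_0]|^{1/2}\right)=o(\tau_n^{-1/2}).
\end{equation}
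Since $\lambda_n=o(\sqrt{\tau_n})$, we have $\|\eps_n\|_X\to0$, and so $\langle Q,\eps_n\rangle\to0$. By conservation of mass,
\begin{equation}\label{rn}
\|r_n\|^2\to m,\qquad\langle u(\bar t_n),r_n\rangle\to m .
\end{equation}

\noindent\textbf{Step 2.} \emph{The excess mass does not concentrate.}
By \eqref{low}, we can choose $R_n\to0$ with $\tau_n/R_n^2\to0$ and $R_n\omega_n\to0$. We have $\|r_n'\|\le\omega_n$ and, by \eqref{point}, $|r_n(x)|\le(\lambda_n+|x|)^{1/2}\omega_n$.

Let $\varphi_n$ be the convolution of $r_n\mathbf 1_{\{|x|>3R_n\}}$ with a standard mollifier supported in $[-R_n,R_n]$. It is supported in $|x|\ge2R_n$, and
$$\|\varphi_n\|+R_n^2\|\varphi_n''\|\le C,\qquad\|\varphi_n-r_n\|\le\|r_n\|_{L^2(|x|\le3R_n)}+R_n\|r_n'\|\le CR_n\omega_n\to0 .$$
As $T^*-\bar t_n\le2\tau_n$, Lemma \ref{frozen} gives $\langle u^*-u(\bar t_n),\varphi_n\rangle\to0$. By \eqref{rn}, $\langle u^*,r_n\rangle\to m$. The Cauchy--Schwarz inequality yields $\|u^*\|^2\ge m$. Since $u(t)\rightharpoonup u^*$, we conclude that
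\begin{equation}\label{upper}
\lim_{t\to T^*}\|u(t)-u^*\|^2=M[u_0]-\|u^*\|^2\le M[Q].
\end{equation}

\noindent\textbf{Step 3.} \emph{Proof of \eqref{resol}.}
We now follow \cite{CFG}. Let $t_n\to T^*$ be an arbitrary sequence. Put $\lambda_n=\lambda(t_n)$, with $\lambda(t)$ as in the statement, and $v_n=\lambda_n^{1/2}u(\lambda_n\,\cdot,t_n)$. Then $\|v_n'\|=\|Q'\|$ and $E[v_n]\to0$. Along a subsequence, $v_n\rightharpoonup V$ in $H^1$, and Lemma \ref{compact}(i) gives
$$P_b[V]=(\sigma+1)\|Q'\|^2 .$$
So $V\ne0$ and $E[V]\le0$. By \eqref{GN}, $M[V]\ge M[Q]$.

The functions $z_n=v_n-\lambda_n^{1/2}u^*(\lambda_n\,\cdot)$ also tend weakly to $V$ in $L^2$, because $\lambda_n\to0$. By \eqref{upper}, $\lim\|z_n\|^2\le M[Q]$. Hence $M[V]=M[Q]$, and $z_n\to V$ strongly. Now \eqref{GN} gives $E[V]=0$, so $\|V'\|=\|Q'\|$, and $V=e^{i\gamma}Q$ by (B). As the sequence was arbitrary,
$$\min_\gamma\|u(t)-u^*-Q_{\lambda(t),\gamma}\|\to0 .$$
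This is \eqref{resol}, and the convergence of $|u(t)|^2$ follows from it.

\medskip\noindent\textbf{Step 4.} \emph{The scale.}
Suppose that $(T^*-t_n)/\lambda_n^2$ is bounded along a sequence as in Step 3. Let $u_n$ be the solution with data $v_n$, and let $s_n$ be the first positive time at which $\|\partial_xu_n\|=2\|Q'\|$. Then $s_n$ is bounded, and we may assume that $s_n\to s_\infty$. By (A), $u_n$ is bounded in $H^1$ on $[0,s_\infty+c]$ for some $c>0$. By Lemma \ref{limits} and uniqueness, $u_n(s_n)\rightharpoonup e^{i(\gamma+s_\infty)}Q$ in $H^1$. Lemma \ref{compact}(i) and $E[u_n]\to0$ then give $\|\partial_xu_n(s_n)\|\to\|Q'\|$, a contradiction. So $\lambda(t)=o(\sqrt{T^*-t})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Let $\tilde u$ be given by \eqref{pc}. If it extends to time $0$, then $\tilde u(s)\to u^*:=\tilde u(0)$ in $L^2$ as $s\uparrow0$. Otherwise, Theorem \ref{quant} gives $\tilde u(s)-Q_{\tilde\lambda(s),\tilde\gamma(s)}\to u^*$ in $L^2$, with $\tilde\lambda(s)=o(\sqrt{|s|})$.

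The map $g\mapsto t^{-1/2}e^{ix^2/4t}g(x/t)$ is an isometry of $L^2$. By the usual asymptotics of the free flow, it sends $u^*$ to $e^{it\partial_x^2}u_++o(1)$, where $\hat u_+(\xi)=\sqrt{4\pi i}\,u^*(2\xi)$. It sends the ground state term to $e^{ix^2/4t}Q_{\lambda(t),\gamma(t)}$, where $\gamma(t)=\tilde\gamma(-1/t)$ and $\lambda(t)=t\tilde\lambda(-1/t)=o(\sqrt t)$. Since $\lambda(t)^2/t\to0$, the factor $e^{ix^2/4t}$ can be dropped with an error $o(1)$ in $L^2$.
\end{proof}

\section{A remark on the size of the data}\label{sharp}
Odd solitary waves show that the factor $1-b$ in \eqref{size} cannot be improved.

\begin{prop}
There is an absolute constant $C_0$ such that, for all $b<1$ close to $1$, problem \eqref{PVI} has a finite time blow-up solution with
$$(1-b)M[u_0]\le C_0M[Q],\qquad M[u_0]>M[Q],\qquad|u(t)|^2\rightharpoonup M[u_0]\,\delta_0\quad\text{as } t\to T^*.$$
\end{prop}
\begin{proof}
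Let $\mathcal J$ be the infimum of $\|f'\|^2M[f]^\sigma/P_b[f]$ over nonzero real odd $f\in H^1$. It is positive by \eqref{GN}. A fixed test function supported in $1\le|x|\le2$ shows that $\mathcal J\le C/\nu$, with $C$ absolute. Normalizing a minimizing sequence by $\|f_n\|=\|f_n'\|=1$ and using Lemma \ref{compact}(i), we obtain a minimizer $\Phi$.

After multiplication by a constant and a rescaling, $E[\Phi]=0$ and $M[\Phi]=\sigma\|\Phi'\|^2$. The Euler--Lagrange equation is then \eqref{ground}. It holds against even test functions by parity, and it implies that $\Phi$ decays exponentially. Moreover, $M[\Phi]^\sigma=(\sigma+1)\mathcal J$, so $\nu M[\Phi]\le C\le C_0M[Q]$ by Lemma \ref{Qb}. Since $\Phi$ is odd and has zero energy, (B) gives $M[\Phi]>M[Q]$. By (C),
$$u(x,t)=(1-t)^{-1/2}\exp\left(\frac{i(4-x^2)}{4(1-t)}\right)\Phi\left(\frac{x}{1-t}\right)$$
is a solution, and it has the required properties.
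\end{proof}

\end{document}
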